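\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\ee}{\mathbf{e}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\La}{\varLambda}
\newcommand{\dif}{\mathrm{d}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[AKLT model on graphs of bounded degree]{On the spectral gap of
the AKLT model on graphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Affleck--Kennedy--Lieb--Tasaki (AKLT) antiferromagnet on
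an arbitrary finite graph, with spin $d/2$ at each vertex of
degree~$d$. We prove that its spectral gap is bounded below by an
absolute constant on all graphs of maximum degree three, and that this
fails for maximum degree four. The proof uses no computer calculation.
It covers the hexagonal lattice, trivalent lattices in any dimension,
trees and cubic expanders alike. If every edge of a graph of maximum
degree $\Delta$ is subdivided $n$ times, we show that the gap is
uniformly positive for $\Delta\le3^n+1$, but not for
$\Delta\ge3^{n+1}+1$; the previous general condition required $n$ to
grow linearly in~$\Delta$. The main tool is a criterion that derives
the quantum gap from the response of a classical finite-state model to
its boundary fields. For degree three this model has six states, and
its response is controlled by a contracting recursion.
\end{abstract}

\maketitle

\tableofcontents

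\section{Introduction}\label{sec:1}

\subsection{Background and motivation}\label{sec:1.1}

Affleck, Kennedy, Lieb and Tasaki \cite{AKLT} introduced a family of
isotropic quantum antiferromagnets whose ground states, the
\emph{valence-bond solids}, can be written down exactly. Their spin-1
chain gave the first rigorous example of the gapped phase predicted by
Haldane. The construction makes sense on every graph \cite{AAH,KK}, and
the spin-$3/2$ state on the hexagonal lattice is a universal resource
for measurement-based quantum computation \cite{Miyake,WAR}.

The basic problem, raised in \cite{AKLT}, is to decide when these
models have a spectral gap. The answer should depend on the degree of
the graph. On a Cayley tree, correlations decay by a factor $1/3$ per
edge, and N\'eel order appears when the degree is at least five
\cite{AKLT,FNW}. On the hexagonal lattice the ground state is unique
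and has exponentially decaying correlations \cite{KLT}, and a gap was
conjectured in \cite{AKLT}.

Decay of correlations does not in general imply a gap, and progress on
this problem has come from finite-size criteria in the spirit of Knabe
\cite{Knabe}. In 2020, Lemm, Sandvik and Wang \cite{LSW} and Pomata and
Wei \cite{PW20} verified such criteria for the hexagonal lattice by
large numerical computations; the latter paper also treats several
other planar lattices of degree three. Each lattice needs a computation
of its own. Analytic proofs are available for \emph{decorated} graphs,
in which every edge is replaced by a sufficiently long chain
\cite{ALLNY,LY,PW19}. To our knowledge, the problem has remained open
for general graphs of degree three, and no proof without numerical
input has been given even for the hexagonal lattice.

In this paper we determine the degrees for which the gap is uniformly
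positive: they are exactly $\Delta\le3$. We first show that the AKLT
Hamiltonian dominates the Dirichlet form of a block dynamics for a
\emph{classical} spin system. We then analyse that system by a recursive
coupling. As in the work of Bogachev and Rozikov \cite{BR} on the Potts model on a
Cayley tree, the surroundings of a vertex are encoded in an effective
field, and one step of the resulting recursion is shown to contract,
uniformly in this field. The decisive refinement, similar to one in \cite[Theorem~2.3
and Remark~4.2]{BR}, is to take the supremum only over the fields that
the recursion itself can produce. In our setting, this refinement is
what brings the contraction coefficient below the critical value.

\subsection{Set-up}\label{sec:1.2}

\subsubsection{Graphs}
Graphs $G=(V,E)$ are simple and, except in Corollary~\ref{cor:inf},
finite. The degree of $v\in V$ is $d_v$. Let $\GG_\Delta$ be the class
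of graphs with at least one edge and with all degrees at most $\Delta$.
For $\La\subseteq V$, let $E_\La$ be the set of edges with both
endpoints in $\La$, and $\partial\La$ the set of edges with exactly one
endpoint in $\La$. The endpoint of $e\in\partial\La$ in $\La$ is
denoted $v(e)$; the other one is its \emph{outer} endpoint.

The decorated graph $G^{(n)}$ is obtained by inserting a chain of $n$
new vertices into each edge of $G$, so that $G^{(0)}=G$. The original
vertices are called \emph{hubs}.

\subsubsection{The AKLT model}
Let $\HH_v$ be the space of homogeneous polynomials of degree $d_v$ in
$\zeta_v\in\mathbb{C}^2$, with the $L^2$ inner product given by the
uniform probability measure on the unit sphere of $\mathbb{C}^2$. This
is the representation of $SU(2)$ with spin $d_v/2$. Put
$\HH=\bigotimes_{v\in V}\HH_v$. For an edge $e=uv$, let $P_e$ be the
orthogonal projection onto the subspace where the total spin of $u$ and
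$v$ takes its maximal value $(d_u+d_v)/2$. The AKLT Hamiltonian is
\begin{equation}\label{eq:H}
H=H_G:=\sum_{e\in E}P_e.
\end{equation}
Orient the edges arbitrarily, and set $s_{uv}:=\det(\zeta_u,\zeta_v)$.
The kernel of $H$ is spanned by the valence-bond state (see
Lemma~\ref{lm:ker})
\begin{equation}\label{eq:Psi}
\varPsi:=\prod_{e\in E}s_e.
\end{equation}
The \emph{spectral gap} $\gamma(G)$ is the smallest non-zero eigenvalue
of $H_G$.

\subsubsection{The classical model}
Write $\dif x$ for the uniform probability measure on
$S^2\subset\mathbb{R}^3$, and $|\cdot|$ for the Euclidean norm. A
\emph{quadrature of order} $\Delta$ is a finite set $X\subset S^2$ with
more than $\Delta$ points, together with positive weights $\pi(x)$,
such that $\sum_{x\in X}\pi(x)f(x)=\int f(x)\,\dif x$ for all
polynomials $f$ of degree at most~$\Delta$. For instance, the
octahedron
\[
\OO:=\{\pm\ee_1,\pm\ee_2,\pm\ee_3\},\qquad\pi\equiv\tfrac16,
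\]
is a quadrature of order $3$.

Let $G\in\GG_\Delta$, and let $(X,\pi)$ have order $\Delta$. For
$\La\subseteq V$ and a \emph{boundary field} $\eta\in X^{\partial\La}$,
define a probability measure on $X^\La$ by
\begin{equation}\label{eq:mu}
\mu_\La^\eta(\sigma)\propto\prod_{v\in\La}\pi(\sigma_v)
\prod_{uv\in E_\La}(1-\sigma_u\cdot\sigma_v)
\prod_{e\in\partial\La}(1-\sigma_{v(e)}\cdot\eta_e).
\end{equation}
An edge factor vanishes only if its two arguments are equal. Since $X$
has more than $\Delta$ points, greedy colouring shows that the
normalizing constant is positive for \emph{every} $\eta$. We write
$\mu:=\mu_V$. If some of the spins in $\La$ are conditioned upon, the
others again have a law of the form \eqref{eq:mu}, with each fixed spin
acting as the boundary field on the edges that leave it.

Given a metric $\varrho$ on $X$, let $W$ denote the Kantorovich
distance between probability measures on $X^\La$. Thus $W$ is the
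minimum, over all couplings, of the expected value of
$\sum_{v\in\La}\varrho(\sigma_v,\sigma'_v)$.

\begin{definition}
The \emph{response} of $G$ is \emph{bounded by} $B$, with respect to
$(X,\pi,\varrho)$, if for all $\La\subseteq V$ and
$\eta,\eta'\in X^{\partial\La}$
\begin{equation}\label{eq:resp}
W\bigl(\mu_\La^\eta,\mu_\La^{\eta'}\bigr)\le
B\sum_{e\in\partial\La}\varrho(\eta_e,\eta'_e).
\end{equation}
\end{definition}

By the triangle inequality, it is enough to check \eqref{eq:resp} for
fields that differ on a single edge.

\subsubsection{Layout}
Section~\ref{sec:2} contains the statements and a comparison with
earlier work. The algebraic facts and the one-site estimates that we
need are proved in Section~\ref{sec:3}. The lower bounds on the gap are
established in Section~\ref{sec:4}, and their sharpness in
Section~\ref{sec:5}.

\section{Results}\label{sec:2}

\subsection{Gap criterion}

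Our first theorem passes from the classical model to the quantum one.
It holds for every degree.

\begin{theorem}\label{th:crit}
For every integer $\Delta\ge2$ and every $B>0$ there is
$\gamma_0(\Delta,B)>0$ with the following property. If
$G\in\GG_\Delta$, and the response of $G$ is bounded by $B$ with
respect to some quadrature of order $\Delta$ and some metric, then
$\gamma(G)\ge\gamma_0(\Delta,B)$.
\end{theorem}

\subsection{Uniform gap results}

The main result of the paper is the following.

\begin{theorem}\label{th:3}
There is an absolute constant $\gamma_*>0$ such that
$\gamma(G)\ge\gamma_*$ for every graph $G$ of maximum degree at most
three with at least one edge.
\end{theorem}

No planarity, symmetry, bipartiteness or bound on the girth is assumed.
For infinite graphs we obtain a gap in the usual operator-algebraic
sense.

\begin{corollary}\label{cor:inf}
Consider an infinite graph of maximum degree at most three. Let
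$\omega$ be any limit point of the valence-bond states along an
exhaustion by finite induced subgraphs. Then every local observable $A$
satisfies
\begin{equation}\label{eq:GNS}
\omega\bigl(A^*[H,A]\bigr)\ge
\gamma_*\bigl(\omega(A^*A)-|\omega(A)|^2\bigr).
\end{equation}
\end{corollary}

In other words, in the GNS representation of $\omega$ the Hamiltonian
has a simple eigenvalue $0$ and no spectrum in $(0,\gamma_*)$.

For larger degrees, a logarithmic number of decorations is enough.

\begin{theorem}\label{th:dec}
If $n\ge1$ and $2\le\Delta\le3^n+1$, then
$\inf_{G\in\GG_\Delta}\gamma(G^{(n)})>0$.
\end{theorem}

\begin{example}
One decoration suffices for all graphs of degree at most four, such as
the square, kagome and diamond lattices. Two suffice up to degree ten.
For $\mathbb{Z}^d$, any $n\ge\max\{1,\log_3(2d-1)\}$ will do.
\end{example}

\subsection{Vanishing of the gap}

\begin{theorem}\label{th:no}
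If $n\ge0$ and $\Delta\ge3^{n+1}+1$, then
$\inf_{G\in\GG_\Delta}\gamma(G^{(n)})=0$.
\end{theorem}

Taking $n=0$ and recalling Theorem~\ref{th:3}, we obtain a complete
answer for undecorated graphs.

\begin{corollary}
The AKLT model is uniformly gapped on $\GG_\Delta$ if and only if
$\Delta\le3$.
\end{corollary}

For each $\Delta\ge4$, Theorems \ref{th:dec} and \ref{th:no} leave at
most one value of $n$ undecided, and none if $\Delta-1$ is a power of
three.

\begin{remark}
Theorem~\ref{th:no} is proved using graphs of large girth, and it does
not exclude a gap on particular lattices of degree four. We do not
settle the undecorated square, kagome or diamond lattices.
Theorem~\ref{th:crit} gives a purely classical sufficient condition for
them, for example in terms of the twelve-state model on the
icosahedron.
\end{remark}

\subsection{Some comments on earlier work}

For the hexagonal lattice, and for the other planar lattices in
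\cite{PW20}, Theorem~\ref{th:3} replaces the numerical step of
\cite{LSW,PW20} by an analytic argument. Those papers give explicit
lower bounds, whereas we make no attempt to evaluate $\gamma_*$. Note
also that in \eqref{eq:H} a vertex of smaller degree carries a smaller
spin, so that the ground state is always unique; open boundary
conditions with degenerate ground states are not considered here.

Abdul-Rahman et al.\ \cite{ALLNY} proved a gap for the hexagonal
lattice with $n\ge3$ decorations. Decorated square and diamond lattices
were treated in \cite{PW19,GPW}, with numerical input for the smallest
$n$. The closest general result is that of Lucia and Young \cite{LY},
who obtained a gap on every decorated graph when $n$ exceeds a linear
function of~$\Delta$. Theorem~\ref{th:dec} lowers this requirement to
$\log_3(\Delta-1)$.

Several ingredients of the proofs are borrowed. The polynomial
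description of the model, the classical weight
$\prod(1-x_u\cdot x_v)$ and the single-mode trial state of
Section~\ref{sec:5} go back to \cite{AAH,KLT}. The six octahedral
states underlie the measurement used in \cite{Miyake,WAR}. It is well
known that a reversible Markov chain is unitarily equivalent to a
frustration-free Hamiltonian \cite{Henley,VWPC}; see \cite{HPS} for
states with arbitrary phases. The AKLT Hamiltonian is not given in this
form, and the point of Theorem~\ref{th:crit} is that a local comparison
with one is enough. Recursive couplings with boundary conditions on
edges are due to Goldberg, Martin and Paterson \cite{GMP}. Condition
\eqref{eq:resp} is a version of \emph{coupling independence}, and
Lemma~\ref{lm:var} adapts the local-to-global arguments of
\cite{CF,CLV}; we prove it in full.

\section{Auxiliary lemmas}\label{sec:3}

We begin with two facts about polynomials. The first is well known
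\cite{AAH,KLT}.

\begin{lemma}\label{lm:ker}
Let $A\subseteq E$. A vector $\psi\in\HH$ is annihilated by all $P_e$,
$e\in A$, if and only if it is divisible by $\prod_{e\in A}s_e$. In
that case the quotient does not depend on $\zeta_v$ whenever $A$
contains all edges at $v$.
\end{lemma}

\proof
Let $e=uv$. Setting $\zeta_u=\zeta_v$ maps $\HH_u\otimes\HH_v$ onto the
homogeneous polynomials of degree $d_u+d_v$, and this map commutes with
$SU(2)$. The spin $(d_u+d_v)/2$ occurs once in $\HH_u\otimes\HH_v$, so
the kernel of the map is $\ker P_e$. By homogeneity, $\psi$ vanishes
for $\zeta_u=\zeta_v$ if and only if it vanishes on the zero set of the
irreducible polynomial $s_e$, that is, if and only if $s_e$ divides
$\psi$. Different edges give coprime polynomials, which proves the
first claim. The second follows by counting degrees in $\zeta_v$.
\endproof

For a unit vector $\zeta\in\mathbb{C}^2$, define $x(\zeta)\in S^2$ by
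$\zeta\zeta^*=\frac12(I+x(\zeta)\cdot\boldsymbol{\tau})$, where
$\boldsymbol{\tau}$ is the vector of Pauli matrices. If $\zeta$ is
uniformly distributed, then so is $x(\zeta)$. Also,
\begin{equation}\label{eq:det}
|\det(\zeta,\zeta')|^2=1-|\langle\zeta,\zeta'\rangle|^2
=\tfrac12\bigl(1-x(\zeta)\cdot x(\zeta')\bigr).
\end{equation}
Given a quadrature $(X,\pi)$, fix one preimage $\zeta(x)$ of each
$x\in X$. For $\psi\in\HH$ and $\sigma\in X^V$, put
\[
\hat\psi(\sigma):=\psi\bigl((\zeta(\sigma_v))_{v\in V}\bigr),\qquad
\pi(\sigma):=\prod_{v\in V}\pi(\sigma_v).
\]

\begin{lemma}\label{lm:iso}
If $G\in\GG_\Delta$ and $(X,\pi)$ has order $\Delta$, then
\begin{equation}\label{eq:iso}
\|\psi\|^2=\sum_{\sigma\in X^V}\pi(\sigma)\,|\hat\psi(\sigma)|^2\quad
(\psi\in\HH),\qquad
\mu(\sigma)=\frac{\pi(\sigma)\,|\hat\varPsi(\sigma)|^2}{\|\varPsi\|^2}.
\end{equation}
\end{lemma}

\proof
As a function of $\zeta_v$, each monomial of $|\psi|^2$ is a product of
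$d_v$ entries of the matrix $\zeta_v\zeta_v^*$. Hence $|\psi|^2$ is a
polynomial of degree at most $\Delta$ in each $x(\zeta_v)$, and the
quadrature integrates it exactly. The second formula follows from the
first and from \eqref{eq:det}.
\endproof

The next two lemmas concern the octahedron. We equip $\OO$ with the
metric $\varrho(x,y):=1-x\cdot y$, which equals $1$ for orthogonal
points and $2$ for antipodal ones. For a probability measure $p$ on
$\OO$, write
\[
m:=\sum_{y\in\OO}y\,p(y),\qquad q_i:=p(\ee_i)+p(-\ee_i),
\]
so that $p(\pm\ee_i)=\frac12(q_i\pm m_i)$ and $q_1+q_2+q_3=1$. Consider
the compact convex sets
\begin{align*}
\PP_1&:=\bigl\{p\colon|m|\le\tfrac12,\ \ q_i\le\tfrac12\text{ for all
}i\bigr\},\\
\PP_2&:=\bigl\{p\colon|m|\le\tfrac4{13},\ \ q_i\le\tfrac5{13}\text{ for
all }i,\ \ |m_i|\le q_j\text{ for all }i\ne j\bigr\}.
\end{align*}
Both are invariant under the symmetries of $\OO$. For $p\in\PP_1$ and
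$a\in\OO$, define the tilted measure
\[
p^a(y):=\frac{(1+a\cdot y)\,p(y)}{1+a\cdot m}.
\]

\begin{lemma}\label{lm:one}
There are constants $w_1<1$ and $w_2<\frac12$ such that, for $j=1,2$,
\[
W(p^a,p^b)\le w_j\,\varrho(a,b),\qquad p\in\PP_j,\quad a,b\in\OO.
\]
\end{lemma}

\proof
By the triangle inequality and symmetry, we may take $a=\ee_1$ and
$b=\ee_2$. By compactness, it suffices to prove the strict inequality
$W(p^a,p^b)<1/j$ for each $p\in\PP_j$.

By Kantorovich duality, $W(p^a,p^b)$ is the maximum of $p^a(h)-p^b(h)$
over $1$-Lipschitz functions $h$. We may assume $h$ to be
integer-valued, because $h$ is the average of the $1$-Lipschitz
functions $\lfloor h+t\rfloor$, $0\le t<1$. Such a function either has
oscillation at most $1$, or has the form $\mathrm{const}\pm y_i$.
Therefore,
\[
W(p^a,p^b)=\max\{D,|D_1|,|D_2|,|D_3|\},\qquad D_i:=p^a(y_i)-p^b(y_i),
\]
where $D$ is the total variation distance between $p^a$ and $p^b$.

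The signed measure $p^a-p^b$ does not take opposite signs at $\ee_3$
and $-\ee_3$, so $|D_3|\le D$. Exchanging the first two coordinates
turns $D_2$ into $-D_1$. Thus we only need to bound $D$ and $|D_1|$.
Since $y_1y_2=0$ on $\OO$,
\begin{equation}\label{eq:D1}
D_1=\frac{q_1+m_1}{1+m_1}-\frac{m_1}{1+m_2},\qquad
1-D_1=\frac{1-q_1}{1+m_1}+\frac{m_1}{1+m_2}.
\end{equation}
We also note that
\begin{equation}\label{eq:common}
p\bigl(\{\ee_1,\ee_2,\ee_3,-\ee_3\}\bigr)=\tfrac12(1+q_3+m_1+m_2).
\end{equation}

\smallskip
(a) Let $p\in\PP_1$. The mass \eqref{eq:common} is positive, so the
supports of $p^a$ and $p^b$ meet, and $D<1$. Since $q_1+m_1\ge0$ and
$m_1<1+m_2$, the first formula in \eqref{eq:D1} gives $D_1>-1$. If
$m_1\ge0$, the second formula gives $D_1<1$. If $m_1=-s<0$, then
$1+m_2>\frac12\ge2s(1-s)$, and again
\[
1-D_1\ge\frac1{2(1-s)}-\frac{s}{1+m_2}>0.
\]

\smallskip
(b) Let $p\in\PP_2$. Then $q_i\ge\frac3{13}$ for all $i$. The numbers
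$1+m_1$ and $1+m_2$ lie in $[\frac9{13},\frac{17}{13}]$, so each is
less than twice the other.

To bound $D$, we may assume that $m_1\le m_2$. The smaller of $p^a(y)$
and $p^b(y)$ is then $p(y)/(1+m_2)$ for $y=\ee_1,\pm\ee_3$, is
$p(y)/(1+m_1)$ for $y=\ee_2$, and is zero otherwise. Summing and using
\eqref{eq:common}, we get
\[
1-D=\frac12+\frac1{2(1+m_2)}
\left[(q_3+m_1)+\frac{(q_2+m_2)(m_2-m_1)}{1+m_1}\right].
\]
Both terms in the square brackets are non-negative. If the first one
vanishes, then $m_1\le-\frac3{13}$, whence
$|m_2|\le\frac{\sqrt7}{13}<\frac3{13}$ and the second one is positive.
Thus $D<\frac12$.

Now drop the assumption $m_1\le m_2$. We have $p^a(\ee_1)\ge
p^b(\ee_1)$ and $p^a(-\ee_1)=0$, so $D_1\ge0$. If $m_1\ge0$, then by
\eqref{eq:D1}
\[
1-D_1\ge\tfrac8{13}(1-m_1)+\tfrac{13}{17}\,m_1\ge\tfrac8{13}.
\]
If $m_1=-s<0$, then $s+|m_2|\le\frac{4\sqrt2}{13}<\frac7{16}$, so that
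$1+m_2\ge\frac9{16}+s$. By \eqref{eq:D1} and the Cauchy--Schwarz
inequality,
\[
1-D_1\ge\frac{8/13}{1-s}+\frac{9/16}{9/16+s}-1
\ge\frac{16}{25}\left(\sqrt{\frac8{13}}+\frac34\right)^2-1>\frac12.
\]
The last step uses $\sqrt{8/13}>0.784$ and $0.64\cdot1.534^2>1.506$.
Hence $|D_1|<\frac12$, and the proof is complete.
\endproof

\begin{remark}
The bound $w_2<\frac12$ is false on $\PP_1$: the measure
$p(y)\propto(1-y_1)^2$ gives $D_1=\frac12$. The next lemma shows that
such strong fields cannot occur at a vertex with two free neighbours.
\end{remark}

\begin{lemma}\label{lm:range}
Let $G\in\GG_3$, $\La\subseteq V$, $\eta\in\OO^{\partial\La}$,
$e\in\partial\La$ and $v=v(e)$. Let $p$ be the law of $\sigma_v$ under
the measure \eqref{eq:mu} with the factor of the edge $e$ deleted. Then
$p\in\PP_1$. If $v$ has two neighbours in $\La$, then $p\in\PP_2$.
\end{lemma}

\proof
Since $\PP_1$ and $\PP_2$ are convex, we may condition on any set of
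spins other than $\sigma_v$. An absent edge is represented by the field
$0$. For vectors $\alpha,\beta$, a probability measure proportional to
$(1+\alpha\cdot y)(1+\beta\cdot y)$ has
\begin{equation}\label{eq:ab}
m=\frac{\alpha+\beta}{3+\alpha\cdot\beta},\qquad
q_i=\frac{1+\alpha_i\beta_i}{3+\alpha\cdot\beta}.
\end{equation}

Conditioning on all other spins gives \eqref{eq:ab} with
$\alpha,\beta\in\OO\cup\{0\}$. If $\alpha=\beta\ne0$, then
$|m|=\frac12$ and the $q_i$ are $\frac12,\frac14,\frac14$. If
$\alpha=-\beta\ne0$, then $m=0$ and the $q_i$ are $0,\frac12,\frac12$.
Otherwise $|m|\le\frac{\sqrt2}3$ and $q_i=\frac13$. This proves that
$p\in\PP_1$.

Suppose that $v$ has two neighbours $v_1,v_2\in\La$, and condition on
the spins outside $\{v,v_1,v_2\}$. We shall use the identity
\begin{equation}\label{eq:int}
\frac16\sum_{x\in\OO}(1-x\cdot y)(1-x\cdot a)(1-x\cdot b)
=1+\frac{a\cdot b+a\cdot y+b\cdot y}{3}.
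\end{equation}

\smallskip
\emph{Case 1: $v_1$ and $v_2$ are not adjacent.} By \eqref{eq:int},
summing over the spin at $v_1$ produces a factor proportional to
$1+\alpha\cdot\sigma_v$, where $\alpha=(a+b)/(3+a\cdot b)$ for some
$a,b\in\OO\cup\{0\}$. As we have just seen, $|\alpha|\le\frac12$. The
same holds for $v_2$, so \eqref{eq:ab} applies with
$|\alpha|,|\beta|\le\frac12$. We check the three conditions in turn.

With $t=|\alpha+\beta|\le1$, we have
$\alpha\cdot\beta\ge\frac12t^2-\frac14$, and so
\[
|m|\le\frac{t}{11/4+t^2/2}\le\frac4{13}.
\]
The inequality $q_1\le\frac5{13}$ is equivalent to
$8\alpha_1\beta_1-5\alpha_2\beta_2-5\alpha_3\beta_3\le2$, and the
left-hand side is at most $8|\alpha||\beta|\le2$. The same applies to
$q_2$ and $q_3$. Finally, for $i\ne j$,
\[
|\alpha_i|+\tfrac12\alpha_j^2\le
|\alpha_i|+\tfrac12\bigl(\tfrac14-\alpha_i^2\bigr)\le\tfrac12,
\]
and likewise for $\beta$. Adding these two bounds gives
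$|\alpha_i+\beta_i|-\alpha_j\beta_j\le1$, that is, $|m_i|\le q_j$.

\smallskip
\emph{Case 2: $v_1$ and $v_2$ are adjacent.} Each of them has at most
one further edge; let $a,b\in\OO\cup\{0\}$ be the fields on these
edges. Summing over $\sigma_{v_1}$ by \eqref{eq:int}, and then over
$\sigma_{v_2}$, we find that the law of $\sigma_v$ is proportional to
\begin{multline*}
\Bigl(1+\frac{a\cdot y}3\Bigr)\Bigl(1+\frac{b\cdot y}3\Bigr)
-\frac{(y+a)\cdot(y+b)}9\\
=\frac{8-a\cdot b+2\,(a+b)\cdot y+(a\cdot y)(b\cdot y)}9.
\end{multline*}
Consequently,
\[
m=\frac{a+b}{12-a\cdot b},\qquad
q_i=\frac{8-a\cdot b+a_ib_i}{24-2\,a\cdot b}
\in\Bigl\{\frac4{13},\frac7{22},\frac13,\frac9{26},\frac4{11}\Bigr\}.
\]
Thus $|m|\le\frac2{11}<\frac4{13}\le q_i<\frac5{13}$, as required.
\endproof

For decorated graphs a cruder estimate will do. It is a form of
Birkhoff's contraction bound \cite{Birkhoff}.

\begin{lemma}\label{lm:birk}
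For all $\Delta\ge2$ and $0<|\varepsilon|<1$, there are a quadrature
$(X,\pi)$ of order $\Delta$ and a number $\theta<|\varepsilon|$ with
the following property. For every probability measure $p$ on $X$ and
all $a,b\in X$, the normalizations of $(1+\varepsilon\,a\cdot y)\,p(y)$
and $(1+\varepsilon\,b\cdot y)\,p(y)$ are at total variation distance
at most $\theta$.
\end{lemma}

\proof
Take the product of the $\Delta$-point Gauss--Legendre rule in the
height $x_3\in(-1,1)$ and the uniform measure on $2\Delta+1$ equally
spaced longitudes. On a circle of latitude, a polynomial of degree at
most $\Delta$ is averaged exactly by these longitudes. Its average is a
polynomial of degree at most $\Delta$ in $x_3$, and $x_3$ is uniformly
distributed under $\dif x$. So this is a quadrature of order $\Delta$.
It has no antipodal pairs, since the number of longitudes is odd.
Therefore,
\[
K:=\max_{a,y,y'\in X}\frac{1+\varepsilon\,a\cdot y}
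{1+\varepsilon\,a\cdot y'}<\frac{1+|\varepsilon|}{1-|\varepsilon|},
\qquad\theta:=\frac{K-1}{K+1}<|\varepsilon|.
\]
Let $s\ge t$ be the masses that the two measures give to some set, and
put $P=\sqrt{s(1-t)}$, $Q=\sqrt{t(1-s)}$. Then $P\le KQ$ by the
definition of $K$, and $P+Q\le1$ by the Cauchy--Schwarz inequality.
Hence $s-t=P^2-Q^2\le\theta\,(P+Q)^2\le\theta$.
\endproof

\section{Proofs of the main results related to the gap}\label{sec:4}

\subsection{Preparatory result for the classical model}

A configuration $\sigma\in X^V$ defines a boundary field on
$\partial\La$, namely its values at the outer endpoints. For
$F\colon X^V\to\mathbb{C}$, let $\varPi_\La F(\sigma)$ be the average
of $F$ when the spins in $\La$ are resampled from \eqref{eq:mu} with
this field. The function $\varPi_\La F$ is defined on all of $X^V$, and
its values on the support of $\mu$ depend only on the values of $F$
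there. On $L^2(\mu)$, the operator $\varPi_\La$ is the orthogonal
projection onto the functions of the spins outside $\La$.

\begin{lemma}\label{lm:var}
Let $G\in\GG_\Delta$, $\Delta\ge2$, have response bounded by $B$. Put
$\ell:=\lceil2+2\Delta B\rceil$ and $k:=\Delta^{\ell+1}$. For each
$F\in L^2(\mu)$ there is a family $\mathscr{K}$ of disjoint, pairwise
non-adjacent subsets of $V$, each with at most $\ell$ vertices, such
that
\[
\Var_\mu F\le2^k\sum_{K\in\mathscr{K}}\|F-\varPi_KF\|_{L^2(\mu)}^2.
\]
\end{lemma}

\proof
Colour $V$ greedily with $k$ colours so that distinct vertices at
distance at most $\ell$ have different colours. For
$R\subseteq\{1,\dots,k\}$, let $U(R)$ be the set of vertices whose
colour is in $R$. Put
$\mathcal{E}(R):=\|F-\varPi_{U(R)}F\|^2_{L^2(\mu)}$, so that
$\mathcal{E}(\{1,\dots,k\})=\Var_\mu F$. We claim that
\begin{equation}\label{eq:step}
\mathcal{E}(R)\le2\max_{i\in R}\mathcal{E}(R\setminus\{i\}),\qquad
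|R|>\ell.
\end{equation}

Consider the operator
$T:=|R|^{-1}\sum_{i\in R}\varPi_{U(R\setminus\{i\})}$. For a function
$\phi$ on $X^V$, let $[\phi]$ be the least constant such that
\[
|\phi(\sigma)-\phi(\sigma')|\le[\phi]\,\varrho(\sigma_u,\sigma'_u)
\]
whenever $\sigma$ and $\sigma'$ differ at a single vertex $u\in U(R)$.
Take such a pair, and let $j$ be the colour of $u$. The terms of
$T\phi$ with $i\ne j$ do not depend on the spin at $u$. In the term
with $i=j$, the boundary field changes on at most $\Delta$ edges. By
\eqref{eq:resp}, this term changes by at most
$[\phi]\,(1+\Delta B)\,\varrho(\sigma_u,\sigma'_u)$ before division by
$|R|$. It follows that
\begin{equation}\label{eq:contr}
[T\phi]\le\frac{1+\Delta B}{|R|}\,[\phi]\le\frac12\,[\phi].
\end{equation}

On $L^2(\mu)$, the operator $T$ is self-adjoint and non-negative, and
$T\varPi_{U(R)}=\varPi_{U(R)}T=\varPi_{U(R)}$. Let $\phi$ be an
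eigenfunction of $T$ with eigenvalue $t$ and with
$\varPi_{U(R)}\phi=0$. Extend it arbitrarily to $X^V$. By
\eqref{eq:contr},
\[
\max\bigl|T^r\phi-\varPi_{U(R)}T^r\phi\bigr|=O(2^{-r}),\qquad
r\to\infty.
\]
On the support of $\mu$ the function inside the modulus equals
$t^r\phi$, so $t\le\frac12$. Hence $I-T\ge\frac12(I-\varPi_{U(R)})$,
which implies \eqref{eq:step}.

Iterating \eqref{eq:step}, we find a set $R$ with $|R|=\ell$ and
$\Var_\mu F\le2^k\mathcal{E}(R)$. Let $\mathscr{K}$ be the family of
connected components of $U(R)$. Each has at most $\ell$ vertices,
because a connected set of $\ell+1$ vertices carries $\ell+1$ different
colours. Given the spins outside $U(R)$, the components are
independent. Thus the projections $\varPi_K$, $K\in\mathscr{K}$,
commute, and their product is $\varPi_{U(R)}$. This gives
$I-\varPi_{U(R)}\le\sum_{K\in\mathscr{K}}(I-\varPi_K)$, and the lemma
follows.
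\endproof

\subsection{Proof of Theorem \ref{th:crit} (gap criterion)}

Let $\psi\in\HH$ be orthogonal to $\varPsi$. The support $\varOmega$ of
$\mu$ consists of the configurations with $\sigma_u\ne\sigma_v$ for all
$uv\in E$. Define $F:=\hat\psi/\hat\varPsi$ on $\varOmega$, and let $c$
be its mean under $\mu$. By Lemma~\ref{lm:iso},
\begin{equation}\label{eq:split}
\|\psi\|^2\le\|\psi-c\,\varPsi\|^2=\|\varPsi\|^2\Var_\mu F
+\sum_{\sigma\notin\varOmega}\pi(\sigma)\,|\hat\psi(\sigma)|^2.
\end{equation}
We bound both terms on the right by
$\langle\psi,H\psi\rangle=\sum_e\|P_e\psi\|^2$.

For $e=uv$, the polynomial $\psi-P_e\psi$ is divisible by $s_e$
(Lemma~\ref{lm:ker}). Hence $\hat\psi(\sigma)=\widehat{P_e\psi}(\sigma)$
whenever $\sigma_u=\sigma_v$. Using Lemma~\ref{lm:iso} again, we get
\begin{equation}\label{eq:bad}
\sum_{\sigma\notin\varOmega}\pi(\sigma)\,|\hat\psi(\sigma)|^2
\le\sum_{e\in E}\|P_e\psi\|^2=\langle\psi,H\psi\rangle.
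\end{equation}

For the variance, let $\ell$, $k$ and $\mathscr{K}$ be as in
Lemma~\ref{lm:var}. For $K\in\mathscr{K}$, put
\[
H_K:=\sum_{e\in E_K\cup\partial K}P_e,
\]
and let $Q_K$ be the orthogonal projection onto $\ker H_K$. The
operator $H_K$ acts on at most $(\Delta+1)\ell$ spins, each of size at
most $\Delta/2$. Up to relabelling, there are only finitely many such
operators. So their non-zero eigenvalues are bounded below by some
$\lambda_0=\lambda_0(\Delta,\ell)>0$, that is,
$I-Q_K\le\lambda_0^{-1}H_K$.

By Lemma~\ref{lm:ker}, $Q_K\psi$ is the product of
$\prod_{e\in E_K\cup\partial K}s_e$ and a polynomial that does not
involve $\zeta_v$ for $v\in K$. Therefore the function
$F_K:=\widehat{Q_K\psi}/\hat\varPsi$ on $\varOmega$ depends only on the
spins outside $K$. Among all such functions, $\varPi_KF$ is the closest
to $F$. Thus, by Lemma~\ref{lm:iso},
\begin{align*}
\|\varPsi\|^2\,\|F-\varPi_KF\|^2_{L^2(\mu)}
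&\le\|\varPsi\|^2\,\|F-F_K\|^2_{L^2(\mu)}\\
&\le\|\psi-Q_K\psi\|^2\le\lambda_0^{-1}\langle\psi,H_K\psi\rangle.
\end{align*}
No edge meets two members of $\mathscr{K}$, so $\sum_KH_K\le H$.
Lemma~\ref{lm:var} now gives
\begin{equation}\label{eq:good}
\|\varPsi\|^2\Var_\mu F\le2^k\lambda_0^{-1}\langle\psi,H\psi\rangle.
\end{equation}
Substituting \eqref{eq:bad} and \eqref{eq:good} into \eqref{eq:split}
proves the theorem, with $\gamma_0=(1+2^k/\lambda_0)^{-1}$.\qed

\subsection{Proofs of Theorem \ref{th:3} and Corollary \ref{cor:inf}
(degree three)}

\subsubsection{Proof of Theorem \textup{\ref{th:3}}}
We use the octahedron with the metric $\varrho(x,y)=1-x\cdot y$. With
$w_1,w_2$ from Lemma~\ref{lm:one}, put
\[
B:=\max\left\{\frac{w_1}{1-w_1},\,\frac{w_2}{1-2w_2}\right\}.
\]
By Theorem~\ref{th:crit}, it suffices to prove \eqref{eq:resp} for all
$G\in\GG_3$. We use induction on $|\La|$; the case $\La=\varnothing$ is
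trivial.

Suppose that $\eta$ and $\eta'$ differ only on the edge $e$, with
$\eta_e=a$ and $\eta'_e=b$. Let $v=v(e)$, let $j\le2$ be the number of
neighbours of $v$ in $\La$, and let $p$ be as in Lemma~\ref{lm:range}.
The laws of $\sigma_v$ under $\mu_\La^\eta$ and $\mu_\La^{\eta'}$ are
$p^{-a}$ and $p^{-b}$. Couple these two laws optimally.

Given the outcome $(y,y')$, the spins in $\La\setminus\{v\}$ have laws
of the form \eqref{eq:mu}. Their boundary fields agree except on the
$j$ edges from $v$, where they equal $y$ and $y'$ respectively. By the
induction hypothesis, these laws can be coupled at expected cost at
most $jB\varrho(y,y')$. We obtain the recursion
\begin{equation}\label{eq:rec}
W\bigl(\mu_\La^\eta,\mu_\La^{\eta'}\bigr)\le(1+jB)\,W(p^{-a},p^{-b}).
\end{equation}
By Lemmas \ref{lm:one} and \ref{lm:range}, the right-hand side is at
most $(1+B)\,w_1\varrho(a,b)$ if $j\le1$, and at most
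$(1+2B)\,w_2\varrho(a,b)$ if $j=2$. Both bounds are at most
$B\varrho(a,b)$ by the choice of $B$. This completes the
induction.\qed

\subsubsection{Proof of Corollary \textup{\ref{cor:inf}}}
The commutator $[H,A]=\sum_e[P_e,A]$ has finitely many non-zero terms.
In all sufficiently large subgraphs of the exhaustion, the vertices
involved in $A$ and in these terms have their full degrees. In such a
subgraph $H\varPsi=0$, so Theorem~\ref{th:3} applied to the vector
$A\varPsi$ gives \eqref{eq:GNS} for the finite-volume state. It remains
to pass to the limit.\qed

\subsection{Proof of Theorem \ref{th:dec} (decorated graphs)}

For any quadrature of order at least two, and also for $\dif x$,
integrating out a chain of $n$ spins gives
\begin{equation}\label{eq:chain}
\int(1-a\cdot x_1)(1-x_1\cdot x_2)\cdots(1-x_n\cdot y)
\prod_{i=1}^n\pi(\dif x_i)=1+\varepsilon\,a\cdot y,
\end{equation}
where $\varepsilon:=(-1)^{n+1}3^{-n}$. Take $(X,\pi)$ and $\theta$ from
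Lemma~\ref{lm:birk} for this $\varepsilon$, and let $\varrho$ be the
discrete metric. Our assumption on $\Delta$ gives $(\Delta-1)\theta<1$.
Put
\[
B_0:=\frac{n+1}{1-(\Delta-1)\theta}.
\]

Let $\La$ be a set of vertices of $G^{(n)}$, and suppose that
$\eta,\eta'$ differ only on $e\in\partial\La$. We first show, by
induction on $|\La|$, that
\begin{equation}\label{eq:hub}
W\bigl(\mu_\La^\eta,\mu_\La^{\eta'}\bigr)\le B_0\quad
\text{if the outer endpoint of $e$ is a hub.}
\end{equation}
Let $v_1=v(e),v_2,\dots,v_n$ be the chain entered by $e$, and let $u$
be the hub at its far end. If one of $v_1,\dots,v_n,u$ lies outside
$\La$, then the component of $v_1$ in $\La$ has at most $n$ vertices,
and $W\le n$.

Otherwise, by \eqref{eq:chain}, the law of $\sigma_u$ is proportional
to $(1+\varepsilon\,\eta_e\cdot y)\,p(y)$, where $p$ does not depend on
$\eta_e$. By Lemma~\ref{lm:birk}, we can couple the two values of
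$\sigma_u$ so that they differ with probability at most $\theta$. Given
$\sigma_u$, the chain is independent of the remaining spins, and we
couple it arbitrarily. For the remaining spins, the boundary fields
agree if the two values of $\sigma_u$ do. If not, the fields differ on
at most $\Delta-1$ edges, all with outer endpoint $u$. The induction
hypothesis gives
\[
W\bigl(\mu_\La^\eta,\mu_\La^{\eta'}\bigr)\le
n+1+\theta(\Delta-1)B_0=B_0,
\]
which proves \eqref{eq:hub}.

If the outer endpoint of $e$ is not a hub, follow the chain from $v(e)$
away from $e$, until it leaves $\La$ or reaches a hub. This path has at
most $n$ vertices in $\La$. Couple their spins arbitrarily, and then
apply \eqref{eq:hub} at most $\Delta-1$ times. We conclude that the
response of $G^{(n)}$ is bounded by $n+(\Delta-1)B_0$, and
Theorem~\ref{th:crit} completes the proof.\qed

\section{Analysis of the model on graphs of large girth}\label{sec:5}

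Here we prove Theorem~\ref{th:no}. Write $\langle\cdot\rangle$ for the
expectation in the normalized valence-bond state. We use the
exponential clustering theorem \cite{HK,NS} in the following form.
Given $\Delta$ and $\gamma>0$, there are $C,\kappa>0$ such that, on
every graph in $\GG_\Delta$ with gap at least $\gamma$, any operators
$T,T'$ of norm at most one acting at distinct vertices $u,v$ satisfy
\begin{equation}\label{eq:clust}
|\langle TT'\rangle-\langle T\rangle\langle T'\rangle|
\le C\,\mathrm{e}^{-\kappa\dist(u,v)}.
\end{equation}

Let $\Delta\ge3^{n+1}+1$, and suppose, to the contrary, that
$\gamma(G^{(n)})\ge\gamma>0$ for all $G\in\GG_\Delta$. Let $G=(V,E)$ be
a $\Delta$-regular bipartite graph of girth $g$. Such graphs exist with
$g$ arbitrarily large: take bipartite double covers of the graphs in
\cite{ES}.

\subsection{Lower bound on the correlations}

For $A\subseteq E$ and distinct $u,v\in V$, define
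\begin{align*}
Z(A)&:=\int\prod_{ab\in A}(1+3^{-n}x_a\cdot x_b)\prod_{a\in V}\dif x_a,\\
c_A(u,v)&:=\frac1{Z(A)}\int x_{u,3}\,x_{v,3}
\prod_{ab\in A}(1+3^{-n}x_a\cdot x_b)\prod_{a\in V}\dif x_a.
\end{align*}
On expanding the products, we obtain monomials with non-negative
coefficients, and every monomial has a non-negative integral. In
particular, $c_A(u,v)\ge0$.

These numbers are quantum correlations on the graph $(V,A)^{(n)}$.
Indeed, let $T_u$ be the self-adjoint operator on $\HH_u$ whose
quadratic form is $\int x_3(\zeta)\,|\psi(\zeta)|^2\,\dif\zeta$. Its
norm is at most one. If $n$ is even, let $\chi_u=\pm1$ according to the
side of the bipartition containing $u$; if $n$ is odd, let $\chi_u=1$.
Using \eqref{eq:det}, \eqref{eq:chain} and the substitution
$x_u\mapsto\chi_ux_u$, we get
\begin{equation}\label{eq:TT}
\langle T_u\rangle=0,\qquad
\chi_u\chi_v\langle T_uT_v\rangle=c_A(u,v).
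\end{equation}

If $ab\in E\setminus A$, then $a$ and $b$ are at distance at least
$g-1$ in $(V,A)$. By \eqref{eq:clust} and \eqref{eq:TT},
$c_A(a,b)\le\delta_g:=C\mathrm{e}^{-\kappa(g-1)}$. Rotation invariance
then gives
\begin{equation}\label{eq:ratio}
\frac{Z(A\cup\{ab\})}{Z(A)}=1+3^{1-n}c_A(a,b)\le1+3\delta_g.
\end{equation}

Now let $u,v$ be joined by a path with $r$ edges, and let $A$ be the
set of edges that do not meet this path. In the expansion of
$Z(E)\,c_E(u,v)$, keep only the terms that use every edge of the path
and no other edge outside $A$. Their sum is $3^{-nr}3^{-r-1}Z(A)$.
Since $E\setminus A$ has at most $\Delta(r+1)$ edges, \eqref{eq:ratio}
yields
\[
c_E(u,v)\ge\tfrac13\,3^{-(n+1)r}(1+3\delta_g)^{-\Delta(r+1)}.
\]
For $1\le r<g/2$, there are $\Delta(\Delta-1)^{r-1}\ge3^{(n+1)r}$
vertices at distance $r$ from $u$. Hence, for every positive integer
$L<g/2$,
\begin{equation}\label{eq:susc}
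\sum_{v\ne u}c_E(u,v)\ge\frac L3\,(1+3\delta_g)^{-\Delta(L+1)}.
\end{equation}

\subsection{Proof of Theorem \ref{th:no}}

On $G^{(n)}$, consider the operator $M:=\sum_{u\in V}\chi_uT_u$. By
\eqref{eq:TT}, the vector $M\varPsi$ is orthogonal to $\varPsi$, and
\[
\langle M^2\rangle\ge\sum_{u\in V}\sum_{v\ne u}c_E(u,v).
\]
If $u$ is not an endpoint of an edge $e$ of $G^{(n)}$, then
$P_eT_u\varPsi=T_uP_e\varPsi=0$. Thus
$\|P_eM\varPsi\|\le2\|\varPsi\|$. The graph $G^{(n)}$ has
$(n+1)\Delta|V|/2$ edges, so
\[
\gamma\,\langle M^2\rangle\le\langle MHM\rangle\le2(n+1)\Delta|V|.
\]
Together with \eqref{eq:susc}, this implies
\[
\frac{\gamma L}3\,(1+3\delta_g)^{-\Delta(L+1)}\le2(n+1)\Delta.
\]
Letting $g\to\infty$ and then $L\to\infty$, we reach a
contradiction.\qed

\end{document}
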